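# The Rényi–Ulam problem up to an additive constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many questions, each with $q$ possible answers, are needed to identify one of $M$ objects if up to $k$ answers may be lies? We determine this number up to an absolute additive constant, simultaneously for all $q$, $M$ and $k$: Berlekamp's lower bound is always tight up to $O(1)$ questions. The strategy is deterministic and runs in polynomial time. For every alphabet, this gives the maximum size of an error-correcting code with noiseless feedback up to a constant factor. In particular it determines the capacity of the $q$-ary adversarial channel with feedback, which was open for every $q\ge3$.

## 1. Introduction

A responder holds an element of $[M]$. A question is a partition of $[M]$ into $q\ge 2$ possibly empty parts, and an answer names one part. Every element outside that part is charged one lie. An element is *live* if it has been charged at most $k$ lies. Let $N_q(M,k)$ be the least number of adaptive questions that leave at most one live element, whatever the answers. Determining $N_q(M,k)$ is the problem of Rényi [13], Berlekamp [3] and Ulam [17]; see the survey [12].

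Let $M_q(n,k)$ be the largest $M$ with $N_q(M,k)\le n$. This is the maximum size of a $q$-ary code of length $n$ that corrects $k$ adversarial errors with noiseless feedback.

Throughout, we use the following parameters, where $\varphi$ is the golden ratio:

$$
(c,\tau_*,\lambda)=\begin{cases}\left(3,\ \frac{3-\sqrt5}{4},\ \varphi\right)&q=2,\\[2pt] \left(2,\ \frac1q,\ q-1\right)&q\ge3.\end{cases}
$$

Put $\operatorname{Vol}(n,j)=\sum_{i\le j}\binom ni(q-1)^i$ and

$$
V_q(M,j)=\min\{n: M\operatorname{Vol}(n,j)\le q^n\},\qquad
B_q(M,k)=\max_{0\le j\le k}\bigl[V_q(M,j)+c(k-j)\bigr].
$$

Berlekamp's volume and translation bounds [3], extended to $q\ge3$ in [1, 2], give $N_q(M,k)\ge B_q(M,k)$ for $M\ge3$.

### Previous upper bounds

**Few lies.** For $q=2$ the problem was solved exactly for $k=1,2,3$ by Pelc [11], Guzicki [7] and Deppe [6]. Spencer [15] solved it for each fixed $k$ and all sufficiently large $M$.

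**Arbitrary $k$.** For $q=2$, Rivest, Meyer, Kleitman, Winklmann and Spencer [14] came within $O(k)$ questions of the volume bound; see also Muthukrishnan [10]. Dagan, Filmus, Kane and Moran [5] treated arbitrary prior distributions. For the uniform prior their bounds differ by $O(k\log k+k\log\log\log M)$.

**Linearly many lies, $q=2$.** Berlekamp [3] and Zigangirov [18] determined the exponential growth rate of $M_2(n,\lfloor pn\rfloor)$.

**Linearly many lies, $q\ge3$.** Here even the growth rate was unknown. The rubber method of Ahlswede, Deppe and Lebedev [1] achieves the optimal rate for $p\ge1/q$ and for countably many $p<1/q$. Lebedev [9] improved the method without closing the gap. See [8] for a recent account of this open problem.

### New results

**Theorem 1.** There is an absolute constant $C$ such that for all $q\ge2$, $M\ge3$ and $k\ge0$,

$$
B_q(M,k)\le N_q(M,k)\le B_q(M,k)+C.
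$$

The upper bound is attained by a deterministic strategy whose encoder and decoder run in time polynomial in $q$, $k$ and $\log M$.

**Corollary 2.** Fix $q\ge 2$. Uniformly over all $k\ge 0$ and $n>ck$,

$$
M_q(n,k)=\begin{cases}\Theta\bigl(q^n/\operatorname{Vol}(n,k)\bigr)&k\le\tau_*n,\\[2pt]
\Theta\bigl(\sqrt{n-ck}\ \lambda^{\,n-ck}\bigr)&k>\tau_*n.\end{cases}
$$

So feedback codes fill a constant fraction of the space at every error fraction up to $\tau_*$. Beyond $\tau_*$ they beat the $\Theta(\lambda^{n-ck})$ messages of the rubber method by an unbounded factor. Inverting the second case gives, for yes/no questions and $k\ge\log_2M$,

$$
N_2(M,k)=3k+\log_\varphi M-\tfrac12\log_\varphi\log M+O(1).
$$

**Corollary 3.** Let $q\ge3$ and let $H_q$ be the $q$-ary entropy function. Then

$$
\lim_{n\to\infty}\frac1n\log_qM_q(n,\lfloor pn\rfloor)=\begin{cases}1-H_q(p)&0\le p\le1/q,\\ (1-2p)\log_q(q-1)&1/q<p<1/2.\end{cases}
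$$

The first case is the new one.

Our results concern arbitrary questions and worst-case length. We make no claim about comparison questions or nonuniform priors, and we have not optimized the constant $C$, which is large.

### The idea

Give each element a *level* that rises by $1$ when the element agrees with the answer and falls by $c-1$ otherwise. To win, it suffices to keep the second-highest level bounded. If elements were divisible and every level were split evenly, Berlekamp's inequalities would say that only $O(1)$ live elements reach level $0$ at any one time. Two obstacles remain: elements are indivisible, and an element that gets far ahead must be separated from its rivals.

We keep most elements in a *bulk* that is split almost fractionally. Rounding remainders, and elements that reach a positive level, move to a *pool* that is handled combinatorially. The bulk is biased against the leader of the pool. The bias grows exponentially with the leader's height and decays exponentially with depth in the bulk. This choice makes its total cost over the whole game a constant factor.

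Exponential weights and balanced splitting are classical [3, 18]. Alternating splits appear in Spencer and Winkler [16], and Cooper and Ellis [4] compare them with a fractional process. The level plays the role of the stack height in the rubber method [1].

We write $d=c-1$ and $x_+=\max(x,0)$. Implied constants are absolute unless stated otherwise.

## 2. The lower bound, and a reformulation

We include the known lower bound for completeness. Under uniformly random answers, each element is live after $n$ questions with probability $\operatorname{Vol}(n,k)/q^n$. Hence $N_q(M,k)\ge V_q(M,k)$. It remains to show that

$$
N_q(M,k-1)\le N_q(M,k)-c\qquad(M\ge3,\ k\ge1).
$$

The *reserve* of a live element is $k$ minus its number of lies. Two live elements with reserves $a,b$ force $a+b+1$ more questions, and that many suffice if no other element is live. Fix an optimal strategy for $k$ lies, of length $n$.

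Let $q\ge3$. If two elements had positive reserve after $n-2$ questions, three more questions would be needed. So the first $n-2$ questions win the game with $k-1$ lies.

Let $q=2$. Three live elements with reserves $a,b,e$ force $a+b+e+2$ more questions: side with the majority of the three until one dies, then use the bound for two. Run the strategy until the first time $t$ at which at most two elements have positive reserve. At time $t-1$ three elements had positive reserve. Hence $n-t+1\ge5$, and these three are live at time $t$.

If at most one element has positive reserve at time $t$, the game with $k-1$ lies is already won. Otherwise two have reserves $a,b\ge1$, and $n-t\ge a+b+2$. The game with $k-1$ lies can then be finished by time $t+a+b-1\le n-3$. This proves the lower bound.

Now define

$$
\overline M(m,k)=\min_{0\le i\le k}\frac{q^{m+ci}}{\operatorname{Vol}(m+ci,i)}.
$$

The probability $\operatorname{Vol}(t,i)/q^t$ is nonincreasing in $t$. Therefore

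$$
B_q(M,k)\le m+ck\iff M\le\overline M(m,k).\tag{1}
$$

Taking $m=B_q(M,k)-ck\ge1$, the upper bound in Theorem 1 follows from the next statement.

**Proposition 4.** There is an absolute integer constant $C$ such that, if $m\ge1$ and $M\le\overline M(m,k)$, then $N_q(M,k)\le m+ck+C$.

The case $k=0$ is trivial. In Sections 3–6 we fix $m,k\ge1$ and $M\le \overline M(m,k)$.

## 3. An exponential majorant

Choose an integer $j\le k$ and a number $\tau\in(0,\tau_*]$ as follows.

- If $k\le\tau_*(m+ck)$, let $j=k$ and $\tau=k/(m+ck)$.
- Otherwise, let $\tau=\tau_*$ and $j=\lfloor\tau_*m/(1-c\tau_*)\rfloor$.

Put $T=m+cj$. In both cases

$$
j=\lfloor\tau T\rfloor,\qquad \tau\le\tfrac13,\qquad 1-c\tau\ge\tfrac13,\qquad m\le T\le3m.
$$

Define

$$
\beta=\frac{\tau}{(q-1)(1-\tau)},\qquad \gamma=\frac1{q(1-\tau)}\le\frac1\lambda,\qquad W_t(\ell)=\gamma^{t-T}\beta^{j-\ell},
$$

and let

$$
u=\binom Tj(q-1)^jq^{-T}.
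$$

Taking $i=j$ in the definition of $\overline M$ gives $\overline M(m,k)\le1/u$. In particular $Mu\le1$.

**Lemma 5.** There is an absolute constant $A_0$ such that, for $t\ge m$ and $0\le\ell\le k$,

$$
\binom t\ell(q-1)^\ell q^{-t}\le A_0\,u\,W_t(\ell)
\qquad\text{and}\qquad
W_t(\ell)\le\gamma^{\,t-m-c\ell}.
$$

*Proof.* Let $P_t(\ell)=\binom t\ell\tau^\ell(1-\tau)^{t-\ell}$. Then

$$
\binom t\ell(q-1)^\ell q^{-t}=P_t(\ell)\gamma^t\beta^{-\ell}.\tag{2}
$$

Stirling's formula gives the standard estimates

$$
\max_\ell P_t(\ell)=\Theta\bigl((1+\tau t)^{-1/2}\bigr),\qquad P_t(\lfloor\tau t\rfloor)=\Theta\bigl((1+\tau t)^{-1/2}\bigr),\tag{3}
$$

uniformly in $t\ge1$ and $0<\tau\le1/3$. Since $t\ge T/3$, we get $P_t(\ell)\le A_0P_T(j)$. With (2), this is the first inequality.

For the second, let

$$
\rho=\frac{\beta}{\gamma^c}=\frac{q^c\,\tau(1-\tau)^{c-1}}{q-1}.
$$

As a function of $\tau$, this increases on $[0,1/c]$ and equals $1$ at $\tau_*$. We have $W_t(\ell)=\gamma^{t-m-c\ell}\rho^{j-\ell}$. Either $\rho=1$, or $\rho\le1$ and $j=k\ge\ell$. ∎

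## 4. The strategy

After $t$ answers, an element with $\ell$ lies has **level**

$$
s=t-m-c\ell.
$$

An answer raises the levels in the named part by $1$ and lowers all other levels by $d$. At any given time all levels are congruent modulo $c$.

Each element is in the bulk, in the pool, or discarded. Initially all are in the bulk. Pool elements are called *tokens*. They stay in the pool forever, whether live or not.

The strategy uses small constants $\varepsilon,\delta>0$ and an integer $L\ge3$, all chosen below. Define

$$
z_t=(\text{highest level in the pool at time }t\ -\ L)_+,
$$

with $z_t=0$ for an empty pool. Put

$$
h(y)=\min\{1,\delta e^{\varepsilon y}\},\qquad b(z,s)=h(z+\varepsilon s).
$$

**Round $t$** ($t=0,1,\dots$) consists of the following steps.

1. Discard the bulk elements with more than $k$ lies. Move the bulk elements of level $1$ to the pool.
2. For each level $s\le0$, let $b=0$ if $t<m$, and $b=b(z_t,s)$ if $t\ge m$. Set
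$$
p_1=\frac{1-b}{q},\qquad p_2=\dots=p_q=\frac1q\Bigl(1+\frac b{q-1}\Bigr).
$$
If the bulk has $X$ elements of this level, put between $p_iX-2$ and $p_iX$ of them in part $i$, for example $\lfloor p_iX\rfloor$. Move the remaining ones, at most $2q$, to the pool.
3. Partition the pool by the *pool rule* of Section 6. Put discarded elements in any part, and ask the question.

Bulk levels never exceed $1$, so steps 1 and 2 do not change $z_t$. Also $z_t=0$ for $t\le m$, because all levels are then at most $0$.

The bulk and the pool interact only through two conditions, which involve constants $A$ and $R$.

**(A$_t$)** In round $t$, at most $Aq$ elements of each level enter the pool, and each has level at most $\min\{1,R-z_t\}$.

**(Z$_t$)** If the answer in round $t$ is $1$, then $z_{t+1}\le z_t+1$. Otherwise $z_{t+1}\le(z_t-d)_+$.

**Lemma 6 (bulk).** There are absolute constants $\varepsilon,\delta>0$ and $A,R\in\mathbb N$ with the following property. For every $L\ge 3$ and every pool rule, (Z$_0$), …, (Z$_{t-1}$) imply (A$_t$).

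**Lemma 7 (pool).** Let $A,R$ be positive integers. For every $q$ there are an integer $L\ge3$, bounded in terms of $A$ and $R$ alone, and a pool rule that puts a highest token in part $1$, with the following property. If (A$_0$), …, (A$_t$) hold, then at step 3 of round $t$ at most one token has level above $L-3$.

The conclusion of Lemma 7 implies (Z$_t$). Indeed, only the highest token can exceed level $L$ after the answer, and it lies in part $1$.

*Proof of Proposition 4.* Take $\varepsilon,\delta,A,R$ from Lemma 6, and then take $L$ and the pool rule from Lemma 7. By induction, (A$_t$), the conclusion of Lemma 7, and (Z$_t$) hold for every $t$.

After $m+ck+L$ answers, every live element has level at least $L$. Such an element is neither discarded nor in the bulk, so it is a token. At most one token is that high. Finally, $L$ is bounded by an absolute constant. ∎

## 5. The bulk: proof of Lemma 6

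Let $\varepsilon$ be a sufficiently small positive rational, and set

$$
\eta=\varepsilon^2,\qquad\delta=\frac{\eta}{48},\qquad R=\bigl\lceil\varepsilon^{-1}\ln(1/\delta)\bigr\rceil+2.
$$

### 5.1 The levels of entering elements

We show that every bulk element satisfies $s+z_t\le R$ at time $t$. This is clear for $t\le m$. Consider a round $t\ge m$ and an element of level $s\le0$ that stays in the bulk.

If $b(z_t,s)<1$, then $s+z_t\le\varepsilon s+z_t\le R-2$. The sum $s+z$ grows by at most $2$ in one round, so it stays at most $R$.

If $b(z_t,s)=1$, the element is not in part $1$. The answer $1$ lowers its level by $d$ and raises $z$ by at most $1$, so the sum does not increase. Any other answer raises its level by at most $1$. In that case either $z$ falls by at least $d$, and the sum does not increase, or $z_{t+1}=0$, and the new sum is at most $1$.

### 5.2 A one-step inequality

Define

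$$
\kappa=1-\tau-\frac{\tau}{q-1}\in\bigl[\tfrac12,1\bigr],\qquad I(y)=\int_{-\infty}^yh(v)\,dv,
$$

$$
\alpha(s)=1+e^{\eta s},\qquad g(z,s)=\alpha(s)\exp\bigl(-\tfrac34\kappa\,I(z+\varepsilon s)\bigr).
$$

The function $g$ is nonincreasing in $z$. We have $g(z,s)\le\alpha(s)\le3$ for $s\le1$, and $g(0,s)\ge e^{-\delta/\varepsilon}\ge\frac12$ for $s\le0$.

**Claim.** Let $z,z'\ge0$ and $s\le1$ be integers. Suppose that either

- $\sigma=-1$ and $z'\le z+1$, or
- $\sigma=1/(q-1)$ and $z'\le(z-d)_+$.

Then

$$
(1-\tau)\bigl(1+\sigma b(z,s-1)\bigr)g(z,s-1)+\tau\Bigl(1-\frac{\sigma b(z,s+d)}{q-1}\Bigr)g(z,s+d)\le g(z',s).\tag{4}
$$

*Proof.* Write $b=b(z,s)$, and let $\Lambda$ be the left side of (4) divided by $g(z,s)$. The function $\ln h$ is $\varepsilon$-Lipschitz, and $\ln\alpha$ is $\eta$-Lipschitz. So for $v\in\{-1,d\}$,

$$
b(z,s+v)=b+O(\varepsilon b),\qquad
\frac{g(z,s+v)}{g(z,s)}=\frac{\alpha(s+v)}{\alpha(s)}+O(\varepsilon b),\qquad
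\frac{\alpha(s+v)}{\alpha(s)}=1+O(\eta).
$$

Multiplying out gives

$$
\Lambda=\frac{(1-\tau)\alpha(s-1)+\tau\alpha(s+d)}{\alpha(s)}+\sigma\kappa b+O(\varepsilon b).
$$

Since $1-c\tau\ge1/3$, for small $\varepsilon$ we have

$$
(1-\tau)\alpha(s-1)+\tau\alpha(s+d)-\alpha(s)=e^{\eta s}\bigl(-\eta(1-c\tau)+O(\eta^2)\bigr)\le-\tfrac14\eta e^{\eta s}.
$$

Now use $\alpha(s)\le3$ and $\kappa\ge1/2$. For a sufficiently small absolute $\varepsilon\le 0.09$,

$$
\Lambda\le1-\tfrac1{12}\eta e^{\eta s}+\bigl(\sigma+\tfrac18\bigr)\kappa b.\tag{5}
$$

There are three cases.

*Case 1: $\sigma=-1$.* By (5), $\Lambda\le1-\frac78\kappa b$. On the other hand,

$$
\frac{g(z',s)}{g(z,s)}\ge\exp\bigl(-\tfrac34e^{\varepsilon}\kappa b\bigr)\ge1-\tfrac78\kappa b.
$$

*Case 2: $\sigma=1/(q-1)$ and $z\ge d$.* For every $q$ we have $1/(q-1)\le d/2$. So (5) gives $\Lambda\le1+\frac58d\kappa b$. On the other hand,

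$$
\frac{g(z',s)}{g(z,s)}\ge\exp\bigl(\tfrac34e^{-2\varepsilon}d\kappa b\bigr)\ge1+\tfrac58d\kappa b.
$$

*Case 3: $\sigma=1/(q-1)$ and $z<d$.* Here $z\le1$, so $b\le2\delta e^{\eta s}=\eta e^{\eta s}/24$. Then (5) gives $\Lambda\le1$. Also $z'=0$, so $g(z',s)\ge g(z,s)$. ∎

### 5.3 The number of entering elements

For $0\le\ell\le k$, let $X_t(\ell)$ be the number of bulk elements with $\ell$ lies at the start of round $t$. Put $X_t(-1)=0$. We prove that for $t\ge m$,

$$
X_t(\ell)\le2A_0\,W_t(\ell)\,g(z_t,\ t-m-c\ell).\tag{6}
$$

During the first $m$ rounds, each part receives at most a $1/q$ fraction of each bulk level. By Lemma 5 and $Mu\le1$,

$$
X_m(\ell)\le M\binom m\ell(q-1)^\ell q^{-m}\le A_0W_m(\ell).
$$

Since $z_m=0$ and $g(0,s)\ge1/2$ for $s\le0$, this gives (6) for $t=m$.

For the inductive step let $s=t+1-m-c\ell$. If $s>1$, then $X_{t+1}(\ell)=0$. Otherwise, put $\sigma=-1$ if the answer in round $t$ is $1$, and $\sigma=1/(q-1)$ if it is not. Step 2 of the strategy gives

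$$
X_{t+1}(\ell)\le\frac{1+\sigma b(z_t,s-1)}q\,X_t(\ell)+\frac{q-1}q\Bigl(1-\frac{\sigma b(z_t,s+d)}{q-1}\Bigr)X_t(\ell-1).
$$

Both coefficients are nonnegative, and

$$
\frac1qW_t(\ell)=(1-\tau)W_{t+1}(\ell),\qquad \frac{q-1}qW_t(\ell-1)=\tau W_{t+1}(\ell).
$$

So (6) at time $t$, condition (Z$_t$), and (4) give (6) at time $t+1$.

By (6) and Lemma 5, at most $6A_0$ elements enter the pool at level $1$ in any round. At most $2q$ enter at each lower level. Together with Section 5.1, this proves Lemma 6 with $A=\max\{2,\lceil6A_0\rceil\}$. ∎

## 6. The pool: proof of Lemma 7

Rank the tokens so that their levels are $s_1\ge s_2\ge\cdots$, breaking ties arbitrarily. Write $S_r=s_1+\dots+s_r$ and $z=(s_1-L)_+$. We treat small and large alphabets separately, so that $L$ is bounded independently of $q$.

### 6.1 The case $q\le8$

**The rule.** For $q=2$, part $1$ consists of the following tokens, and part $2$ of the rest:

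- ranks $1,3,5,\dots$ if $z=0$;
- ranks $1,4,7,\dots$ if $z\in\{1,2\}$;
- rank $1$ alone if $z\ge3$.

For $3\le q\le8$:

- if $z=0$, deal the tokens in rank order cyclically to parts $1,2,3$;
- if $z\ge1$, put rank $1$ alone in part $1$, and deal the others in rank order alternately to parts $2,3$.

**The invariant.** At most $a=8A$ tokens arrive at each level in each round. Put $D=1000$ and $r_0=12aD^2$, and define

$$
\psi(r)=r\bigl(R+2+D+D\ln(r_0/r)\bigr),\qquad \psi(0)=0,\qquad L=\lceil\psi(2)\rceil+6.
$$

The function $\psi$ is concave, with $\psi'(r)=R+2-D\ln(r/r_0)$.

For $q=2$, let $\omega=3$ and $f(z)=(3z-2)_+/4$. For $q\ge3$, let $\omega=4$ and $f(z)=z/6$. In both cases $f$ is nondecreasing and $0\le f(z)\le z$. Set

$$
U_z(r)=L+\psi(r)-f(z)(r-\omega)_+.
$$

We maintain the following bounds for all $r$ from $2$ to the size of the pool.

**(I)** After the arrivals and before the question, $S_r\le U_z(r)$.

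**(II)** Before the arrivals, $S_r\le U_z(r)-\frac1{12}(r-4)_+$.

The empty pool satisfies (II). Condition (I) gives $s_2\le(L+\psi(2))/2\le L-3$. This is the conclusion of the lemma, and it yields (Z$_t$) for the current round. It remains to check the two transitions.

**Arrivals take (II) to (I).** Suppose that $i$ of the $r$ highest tokens are new. We may assume $i\ge1$. The new tokens have level at most $R-z$, with at most $a$ on each level. So their levels sum to at most

$$
\sum_{v=1}^i\Bigl(R-z-\Bigl\lfloor\frac{v-1}a\Bigr\rfloor\Bigr)\le i(R+1-z)-\frac{i^2}{2a}.
$$

The levels of the $r-i$ old tokens sum to at most

$$
L+\psi(r-i)-f(z)(r-\omega)_++iz-\tfrac1{12}(r-4)_++\tfrac i{12}.\tag{7}
$$

If $r-i\ge2$, this follows from (II) and $f(z)\le z$. If $r-i\le1$, their sum is at most $L+z$. In that case $(r-4)_+\le(r-\omega)_+\le i-1$ and $\psi(r-i)\ge0$, so (7) is at least $L+z$.

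Add the two bounds and use $\psi(r-i)\le\psi(r)-i\psi'(r)$. This gives

$$
S_r-U_z(r)\le iD\ln(r/r_0)-\frac{i^2}{2a}-\frac{(r-4)_+}{12}.
$$

For $r\le r_0$ the right side is nonpositive. For $r>r_0$, maximize over $i$ and use $\ln^2x\le x$ for $x\ge1$. The right side is then at most

$$
\frac{aD^2}2\ln^2(r/r_0)-\frac r{24}\le\frac{aD^2r}{2r_0}-\frac r{24}=0.
$$

**An answer takes (I) to (II).** Let $S'_r$ and $z'$ be the values after the answer, with the tokens ranked afresh.

*The case $r=2$.* Here $U_z(2)=L+\psi(2)$ does not depend on $z$. The total level of two tokens in different parts cannot increase, and ranks $1$ and $2$ are always in different parts.

- Suppose there is no third token, or $s_2>s_3$. A positive gap between levels is at least $c$, so the same two tokens remain highest. Thus $S_2'\le S_2$.
- Suppose $z\ge3$. The top token is alone in its part and remains highest. Thus $S_2'\le S_2$.
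- Otherwise $s_2=s_3$ and $s_1\le L+2$. Since $\psi(3)\le\frac32\psi(2)$ and $\psi(2)\ge12$,
$$
S_2'\le S_2+2=\tfrac12(S_1+S_3)+2\le L+3+\tfrac12\psi(3)\le L+\psi(2).
$$

*The case $r\ge3$.* Let $E_r$ be the total change in level of the tokens that had ranks $1,\dots,r$. If $v$ of them lie in the named part, then $E_r=cv-dr$. Let $\Delta=f(z')-f(z)$. The rule and (Z$_t$) give these upper bounds.

| $q$ | $z$ | answer | $E_r\le$ | $\Delta\le$ |
|---|---|---|---|---|
| $2$ | $0$ | any | $-(r-3)/2$ | $1/4$ |
| $2$ | $1,2$ | $1$ | $2-r$ | $3/4$ |
| $2$ | $1,2$ | $2$ | $0$ | $-1/4$ |
| $2$ | $\ge3$ | $1$ | $3-2r$ | $3/4$ |
| $2$ | $\ge3$ | $2$ | $r-3$ | $-3/2$ |
| $\ge3$ | $0$ | any | $-(r-4)_+/3$ | $1/6$ |
| $\ge3$ | $\ge1$ | $1$ | $2-r$ | $1/6$ |
| $\ge3$ | $\ge1$ | not $1$ | $0$ | $-1/6$ |

In every row $E_r+\Delta\,(r-\omega)_+\le-\frac16(r-4)_+$. Equivalently,

$$
U_z(r)+E_r\le U_{z'}(r)-\tfrac16(r-4)_+.\tag{8}
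$$

We must also account for the change of ranking. Suppose that, before the answer, the tokens of level $s_r$ have ranks $r_1+1,\dots,r_2$. Let $w=\min\{r-r_1,\ r_2-r\}$.

Distinct levels differ by at least $c$, and an answer changes a difference by at most $c$. So a token strictly above another remains at least as high. Hence a new set of $r$ highest tokens arises from the old one by at most $w$ exchanges within this tied block. Each exchange gains at most $c\le3$, so

$$
S'_r\le S_r+E_r+3w.\tag{9}
$$

A long tied block forces slack in (I). Let $i=\min\{w,r-2\}$. Since $w\le r\le 3(r-2)$, we have $w\le3i$. The ranks $r-i+1,\dots,r+i$ are tied, and $r-i\ge2$. Therefore

$$
S_r=\frac{S_{r-i}+S_{r+i}}2\le\frac{U_z(r-i)+U_z(r+i)}2\le U_z(r)-\frac{Di^2}{2r}.\tag{10}
$$

The last step uses the concavity of $-f(z)(r-\omega)_+$ in $r$, and the inequality $(1+x)\ln(1+x)+(1-x)\ln(1-x)\ge x^2$ at $x=i/r$.

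Combining (8), (9) and (10),

$$
S'_r\le U_{z'}(r)-\tfrac16(r-4)_++\Bigl(9i-\frac{500\,i^2}r\Bigr).
$$

For $r\le55$ the bracket is nonpositive, because $i$ is a nonnegative integer. For $r\ge56$ it is at most $81r/2000\le(r-4)/12$. This proves (II).

### 6.2 The case $q\ge9$

**The rule.** Put rank $1$ alone in part $1$. On each level, spread the other tokens as evenly as possible over parts $2,\dots,q$.

Choose an integer $K\ge R+3$ with $4A\cdot3^{3-K}\le1$, and let $L=K+3$. Put

$$
\nu(s)=4\cdot2^{K-s}+4Aq^{(3-s)/2}.
$$

Then $\nu(K)\le5$. We show by induction, starting from the empty pool, that before each question:

- any two tokens have total level at most $2K$;
- each level $s\le K$ holds at most $\nu(s)$ tokens.

The first property gives $s_2\le K=L-3$, as required.

*Pairs.* The total level of two old tokens increases only if both lie in the named part. Then neither has rank $1$, so both have level at most $K$. They cannot both have level $K$, because the at most five tokens of that level lie in distinct parts. Their total is even, so it is at most $2K-2$ before the answer and at most $2K$ after it.

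A pair containing a new arrival has total level at most $(R-z)+(L+z)\le2K$.

*Counts.* Level $K+1$ holds at most one token, and $1\le\nu(K+1)$. So after the answer and the next arrivals, a level $s\le K$ holds at most

$$
\frac{\nu(s-1)}{q-1}+1+\nu(s+1)+Aq\,\mathbf 1_{s\le1}
$$

tokens. For $q\ge9$ we have

$$
\frac2{q-1}+\frac12\le\frac34,\qquad \frac{\sqrt q}{q-1}+\frac1{\sqrt q}\le\frac34.
$$

Hence the two terms involving $\nu$ sum to at most $\frac34\nu(s)$. The other two sum to at most $\frac14\nu(s)$. This completes the induction and the proof of Lemma 7. ∎

## 7. Efficiency and the corollaries

**Efficiency.** The number of rounds is $O(k+\log M)$. Regard the bulk elements with a given number of lies as an ordered list, and store only its length. In step 2, cut each list into consecutive segments. After the answer, form the new lists by concatenating segments in a fixed order. The tolerance in step 2 means that the $p_i$ are needed only to $O(\log M)$ bits.

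At most $Aq(k+1)$ tokens enter the pool in each round. So the pool can be stored explicitly, together with the round and list position at which each token entered.

The encoder follows the position of its element forward through the rounds. The decoder follows the position of the surviving token backward to the initial list. Both take time polynomial in $q$, $k$ and $\log M$. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Here implied constants may depend on $q$. The case $k=0$ is trivial. Let $k\ge1$ and $m=n-ck\ge1$.

Since $\overline M\ge1$, the lower bound of Section 2 and (1) give $M_q(n,k)\le2\overline M(m,k)$. If $m>C$, Proposition 4 and the monotonicity of $\operatorname{Vol}(t,i)$ in $t$ give

$$
M_q(n,k)\ge\lfloor\overline M(m-C,k)\rfloor\ge\tfrac12q^{-C}\,\overline M(m,k).
$$

If $m\le C$, then $\overline M(m,k)\le q^C$, while $M_q(n,k)\ge1$. Thus $M_q(n,k)=\Theta(\overline M(m,k))$ in all cases.

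Use the notation of Section 3. Since $\gamma^c\le\lambda^{-c}\le1/4$, Lemma 5 gives, for every $i\le k$,

$$
\frac{\operatorname{Vol}(m+ci,i)}{q^{m+ci}}\le A_0u\sum_{\ell\le i}\gamma^{c(i-\ell)}\le2A_0u.
$$

Hence $1/(2A_0u)\le\overline M(m,k)\le1/u$.

If $k\le\tau_*n$, then $j=k$ and $T=n$. So $\overline M(m,k)\le q^n/\operatorname{Vol}(n,k)\le1/u$, which proves the first case.

If $k>\tau_*n$, then $\gamma=1/\lambda$ and $\beta=\gamma^c$. By (2) and (3),

$$
u=P_T(j)\,\lambda^{-m}=\Theta\bigl(m^{-1/2}\lambda^{-m}\bigr),
$$

which proves the second case. ∎

**Proof of Corollary 3.** Take logarithms in Corollary 2, and use $\operatorname{Vol}(n,\lfloor pn\rfloor)=q^{nH_q(p)+o(n)}$ for $p\le1/q$. ∎
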